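\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bU}{\mathbf U}
\newcommand{\bx}{\mathbf x}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
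\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rDisc}{rDisc}

\title{On the Cohen--Lenstra--Gerth Conjecture for Abelian Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite abelian group and $e$ a nontrivial primitive idempotent of $\Q_p[\Gamma]$, with character $\chi_e$. Liu conjectured a Cohen--Lenstra law for a module $I_e\cdot e\Cl(K)$, as $K$ runs over the totally real $\Gamma$-extensions of $\Q$ or $\F_q(t)$, and computed weighted moments of this module as $q\to\infty$. We prove the unweighted moment formula for fixed large $q$. When $\chi_e$ has $p$-power order, and so for every abelian $p$-group, we decide the conjecture. It holds over $\F_q(t)$ for every admissible $q$, and it holds over $\Q$ if and only if $\chi_e$ is not a $p$th power. For odd $p$ we find the correct law when it fails. For every $\chi_e$ of order divisible by $p$, we obtain the whole distribution over $\F_q(t)$ once $q$ exceeds a bound depending only on $\Gamma$.
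\end{abstract}

\maketitle

\section{Introduction}

Cohen and Lenstra \cite{CL} predicted the distribution of the odd part of the class group of a quadratic field $K$. At the prime $2$, genus theory forces the class group to be large, and Gerth \cite{Gerth} proposed that the prediction becomes correct once $\Cl(K)$ is replaced by $2\Cl(K)$. Liu \cite{Liu} extended this picture to every abelian Galois group, by identifying the part of the class group that genus theory makes large and conjecturing a law for what remains. The evidence in \cite{Liu} is a weighted moment formula over $\F_q(t)$ in the limit $q\to\infty$.

In this paper we remove both the weight and the limit in $q$. We also decide the conjecture for all abelian $p$-groups, over $\Q$ as well as over $\F_q(t)$.

\subsection{Main results}

Fix a finite abelian group $\Gamma$ and a prime $p$. Let $Q$ be $\Q$, or $\F_q(t)$ with $\gcd(q,p|\Gamma|)=1$ and $p\nmid q-1$. Let $\cA(X)$ be the set of $\Gamma$-extensions $K/Q$ that split completely at $\infty$ and satisfy $\rDisc K\le X$, where $\rDisc K$ is the norm of the product of the ramified primes. We write $\PP_X$ and $\E_X$ for uniform probability and expectation on $\cA(X)$.

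Let $e$ be a nontrivial primitive idempotent of $\Q_p[\Gamma]$. Then $R=e\Z_p[\Gamma]$ is a discrete valuation ring, with uniformizer $\pi$ and residue field $\F$, on which $\Gamma$ acts through a character $\chi_e$. Write the order of $\chi_e$ as $p^nm$ with $p\nmid m$. Let $I_e$ be the smallest of the ideals $(1-\gamma,\sum_{j=1}^{|\gamma|}\gamma^j)R$ with $1\ne\gamma\in\Gamma$, and put
\[
\Cl_e(K)=I_e\cdot\bigl(R\otimes_{\Z_p[\Gamma]}\Cl(K)[p^\infty]\bigr),\qquad
\mu(M)=\frac1{|M|\,|\Aut_R M|}\prod_{i\ge2}(1-|\F|^{-i}).
\]

\begin{conjecture}[{\cite[Conjecture 12.2]{Liu}}]\label{conj}
For every finite $R$-module $M$,
\begin{align}
\lim_{X\to\infty}\PP_X\bigl(\Cl_e(K)\simeq M\bigr)&=\mu(M),\label{P}\\
\lim_{X\to\infty}\E_X\,\#\Sur_R(\Cl_e(K),M)&=1/|M|.\label{M}
\end{align}
\end{conjecture}

\begin{theorem}\label{A}
Let $Q=\F_q(t)$, and let $\Gamma$ and $e$ be arbitrary.
\begin{enumerate}
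\item The moment formula \eqref{M} holds for every $q>q_0(\Gamma,p,M)$.
\item If $p$ divides the order of $\chi_e$, then for every $q>q_0(\Gamma)$ the formula \eqref{P} holds for all $M$.
\end{enumerate}
\end{theorem}

Call $e$ \emph{exceptional} if $Q=\Q$, $m=1$ and $\chi_e$ is trivial on $\Gamma[p]$. The last condition says that $\chi_e$ is the $p$th power of a character of $\Gamma$.

\begin{theorem}\label{B}
Suppose that $\chi_e$ has $p$-power order, as it does whenever $\Gamma$ is a $p$-group.
\begin{enumerate}
\item If $e$ is not exceptional, then \eqref{P} and \eqref{M} hold for all $M$. In particular they hold over $\F_q(t)$ with no lower bound on $q$.
\item If $e$ is exceptional, then each of \eqref{P} and \eqref{M} fails for some $M$. For odd $p$ the two limits are
\[
\bigl(1-\rho+\rho p(p^{\rk M}-1)\bigr)\mu(M)
\qquad\text{and}\qquad
\frac{1+\rho p(p^{\rk M}-1)}{|M|},
\]
where $\rk M=\dim_\F M/\pi M$ and
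\[
\rho=\frac{a}{a+p-1}\cdot\frac{1-p^{-2n}}{p+1},\qquad a=|\Hom(\Z_p^\times,\Gamma)|.
\]
\end{enumerate}
\end{theorem}

For example, take cyclic number fields of degree $9$, with $p=3$ and $\chi_e$ cubic. Then $\rho=2/11$, and the $\F_3$-moment is $23/33$ rather than $1/3$. The deviation comes from the cubic field of conductor $9$, in which every tame prime ramified in the cubic subfield of $K$ splits.

For characters of mixed order we have a criterion valid over both base fields. Let $\theta_e$ be the prime-to-$p$ part of $\chi_e$, let $L\subset K$ be the field it cuts out, and put $h(K)=|\Hom_\Gamma(\Cl(L),R/\pi)|$.

\begin{theorem}\label{C}
Suppose that $p$ is odd, $n\ge1$ and $m>1$. If $\PP_X(h(K)>(\log X)^\epsilon)\to0$ for every $\epsilon>0$, then \eqref{P} holds for all $M$. This hypothesis holds when $Q=\Q$, $p=3$ and $m=2$.
\end{theorem}

Some cases remain open. For $n=0$, Conjecture~\ref{conj} contains the classical Cohen--Lenstra conjecture, and we prove only Theorem~\ref{A}(1). For $n\ge1$ and $m>1$, we do not treat $p=2$, and apart from the cases stated above our result is conditional on the bound for $h(K)$. For exceptional $e$ and $p=2$, we disprove the conjecture but do not find the correct law.

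\subsection{Comparison to previous work}

\subsubsection{Function fields}
In \cite[Theorem 1.2(2)]{Liu}, the formula \eqref{M} is proved after each $K$ is given a weight depending on $M$, and with $q\to\infty$ taken first. The weight is unbounded when $p\mid|\Gamma|$, so that theorem does not determine the unweighted moments. Landesman and Levy \cite{LL} proved \eqref{M} for fixed large $q$ when $p\nmid|\Gamma|$, and we use their topological results. Their bound on $q$ grows with $M$, so it does not give the distribution for any one $q$. Theorems~\ref{A}(2) and~\ref{B} do.

\subsubsection{Number fields}
For $\Gamma=\Z/p\Z$ the distribution was found by Smith \cite{Smith1,Smith2}, and for odd $p$ earlier under GRH by Koymans and Pagano \cite{KP}. Fouvry and Kl\"uners \cite{FK} had treated the $4$-rank of quadratic fields. For general abelian $p$-groups with $p$ odd, Koymans and Liu \cite{KL} determined the quotient $e\Cl(K)/I_e\cdot e\Cl(K)$ for almost all $K$. Theorem~\ref{B} describes the complementary piece.

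\subsection{Methods and outline of the paper}

In Section~\ref{s2} we compare $\Cl_e(K)$ with a Selmer group. As in \cite{KL}, the comparison rests on the vanishing of a dual Selmer group. Section~\ref{s3} divides $\cA(X)$ into product sets of primes. Section~\ref{s4} finds the moments modulo $\pi$, using bilinear sums in the spirit of \cite{FK,Smith2} and a count for random matrices in the spirit of \cite{Wood2}.

Section~\ref{s5} treats the higher powers of $\pi$. The idea that an alternating sum of lifting obstructions over a cube of primes is a Frobenius symbol is due to Smith. Here we show that the relevant cocycles are polynomial functions of the varying primes. The Cauchy--Schwarz inequality then isolates the term of top degree, without a construction of governing expansions. This works for any $n\geq 1$ and allows the residual representation to vary. Section~\ref{s6} contains the input from Hurwitz spaces, and Section~\ref{s7} completes the proofs.

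\subsection{Notation}

We identify $K$ with a surjection $\varphi:G_Q\to\Gamma$, and put $\chi=\chi_e\circ\varphi$ and $\theta=\theta_e\circ\varphi$. The group $G_Q$ acts on $R$-modules through $\chi$. Put $W=\operatorname{Frac}(R)/R$, $A=R/\pi$ and $A'=\Hom(A,\mu_p)$. We assume throughout that $p$ is odd or $m=1$.

We write $\cG_\ell\supset\cT_\ell$ for decomposition and inertia groups, and $|\ell|$ for the norm of $\ell$. For odd $p$, the group $\cG_\infty$ acts trivially on $A$ and nontrivially on $A'$, so these simple $\F_p[G_Q]$-modules are not isomorphic.

Let $\Gamma_p$ be the Sylow $p$-subgroup of $\Gamma$, and let $N=p^3|\Gamma|^2$. A finite prime is \emph{tame} if it does not divide $N$. For tame $\ell$, let $\sigma_\ell\in\cG_\ell$ be a Frobenius element and $\tau_\ell\in\cT_\ell$ a generator of tame inertia that multiplies $\ell^{1/N}$ by a fixed primitive $N$th root of unity. The number of ramified primes of $K$ is $\omega$. For Poitou--Tate duality and the Greenberg--Wiles formula, see \cite[Chapter VIII]{NSW}.

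\section{The class group as a Selmer group}\label{s2}

In this section $K$ is fixed, and $M$ is either $W$ or a finite $R$-module.

\subsection{Finite cocycles}

Let $\ell$ be a finite prime. If $\chi(\cG_\ell)\ne1$, choose $g_\ell\in\cG_\ell$ such that $\chi(g_\ell)$ generates $\chi(\cG_\ell)$, and put $\eta_\ell=(\chi-1)/(\chi(g_\ell)-1):\cG_\ell\to R$. Otherwise let $\eta_\ell$ be the unramified homomorphism that sends a Frobenius element $g_\ell$ to $1$. A cocycle $c$ with values in $M$ is \emph{finite at $\ell$} if $c=\eta_\ell\cdot c(g_\ell)$ on $\cG_\ell$. It is \emph{finite at $\infty$} if it vanishes on $\cG_\infty$.

Coboundaries are finite, and finite local cocycles lift along surjections of modules. If $\chi$ is unramified at $\ell$, finite means unramified. For finite $M$ there are $|M^{\cG_\ell}|$ finite classes at $\ell$. For $M=W$ and $\chi(\cG_\ell)\ne1$, the only finite class is zero.

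A tame prime $\ell$ is \emph{active} if $\theta(\cG_\ell)=1$, $\chi(\tau_\ell)\ne1$ and $\chi(\sigma_\ell)=\chi(\tau_\ell)^{\lambda}$ for some integer $\lambda$. At such a prime we take $g_\ell=\tau_\ell$, so that $c$ is finite exactly when its \emph{defect}
\[
\df_\ell(c)=c(\sigma_\ell)-\eta_\ell(\sigma_\ell)c(\tau_\ell)
\]
vanishes. Note that $\eta_\ell(\sigma_\ell)\equiv\lambda\pmod\pi$. At a tame prime that is not active, the finite classes with values in $A$ are the unramified ones.

Let $\Sel(W)\subset H^1(Q,W)$ be the group of everywhere finite classes. It is finite, because its classes become unramified and trivial at infinity over $K$. Let $H_\chi=\Hom_R(\Sel(W),W)$. Every class in $\Sel(W)[\pi]$ comes from an everywhere finite cocycle with values in $A$, so
\begin{equation}\label{trivial}
\rk H_\chi\le\log_{|\F|}h(K)+O(\omega+1).
\end{equation}

Suppose that we are given a tame \emph{base prime} $z$, with $\theta(\cG_z)\ne1$ if $m>1$ and with $\chi(\cT_z)=\chi(G_Q)$ if $m=1$. For a finite set $T$ of finite primes other than $z$, let $S^T(M)$ be the group of cocycles $G_Q\to M$ that are finite outside $T\cup\{z\}$, and that vanish on $\cG_z$ if $p$ is odd and on $\cT_z$ if $p=2$. Put $S(M)=S^\emptyset(M)$.

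\begin{lemma}\label{rep}
There is a natural isomorphism $S(M)\simeq\Hom_R(H_\chi,M)$. For finite $M$, the surjections correspond to the cocycles $c$ for which $c(G_L)$ maps onto $M/\pi M$.
\end{lemma}

\begin{proof}
Each class in $\Sel(W)$ is trivial at $z$. Since $W^{\cG_z}=W^{G_Q}$, it has exactly one representative vanishing on $\cG_z$. So $S(W)=\Sel(W)$ for odd $p$.

If $p=2$, a cocycle in $S(W)$ is locally divisible by $\pi$ away from $z$. By reciprocity in $H^2(Q,\F_2)$, it is divisible at $z$ too. The group $H^1(\cG_z,W)=H^1(\cG_z/\cT_z,W[\pi])$ is killed by $\pi$. Hence the cocycle is a coboundary on $\cG_z$, and it vanishes there because it vanishes on $\cT_z$. Again $S(W)=\Sel(W)$.

For finite $M$, the conditions defining $S(M)$ can be tested on all maps $M\to W$. Thus $S(M)=\Hom_R(\Hom_R(M,W),S(W))=\Hom_R(H_\chi,M)$. The last assertion follows because a nonzero element of $S(A)$ is nonzero on $G_L$, as $p\nmid[L:Q]$.
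\end{proof}

The group $S(A)$ is a Selmer group in $H^1(Q,A)$. Let $S'\subset H^1(Q,A')$ be its dual Selmer group, and let $S'_T\subset S'$ consist of the classes that are trivial at all primes of $T$. If $T$ consists of active primes, the Greenberg--Wiles formula gives
\begin{equation}\label{wiles}
\dim_\F S^T(A)=|T|-1+\dim_\F S'_T.
\end{equation}
Here $\infty$ contributes $-1$, and the contribution of $z$ cancels that of $H^0(Q,A)$ and $H^0(Q,A')$.

\begin{lemma}\label{lift}
Suppose that $S'_T=0$, and let $M'\to M$ be a surjection whose kernel $M_0$ is finite and killed by $\pi$. If $c\in S^T(M)$ lifts to a local cocycle at each prime of $T$, then it lifts to $S^T(M')$.
\end{lemma}

\begin{proof}
Outside $T\cup\{z\}$ choose finite local lifts. At $z$ take the zero lift if $p$ is odd. If $p=2$, reciprocity gives a lift at $z$, and we make it vanish on $\cT_z$ by adding a homomorphism $\cG_z\to M_0$.

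The module $A'$ is split by an extension of degree prime to $p$, so $H^1(Q,A')$ has no nonzero locally trivial class. By duality neither has $H^2(Q,A)$, and $c$ has a global lift. It differs from the local lifts by classes with values in $M_0$, almost all unramified. Since $S'_T=0$, Poitou--Tate duality gives a global class that agrees with these, modulo the local conditions, at every place outside $T$. Subtract it, and adjust by a coboundary to meet the condition at $z$.
\end{proof}

\subsection{Comparison with the class group}

Write $I_e=(\iota)$. The ideal attached to $\gamma$ in the definition of $I_e$ is $(1-\chi_e(\gamma))$ if $\chi_e(\gamma)\ne1$, and is $(|\gamma|)$ otherwise. If $p\mid|\Gamma|$, choose $\gamma_e\in\Gamma_p\setminus\{1\}$ whose ideal is $I_e$. Then $\iota$ divides both $|\gamma_e|$ and $1-\chi_e(\gamma_e)$.

\begin{proposition}\label{compare}
We always have $\rk\Cl_e(K)\le\rk H_\chi+O(1)$, and $\Cl_e(K)\simeq H_\chi$ if $p\nmid|\Gamma|$. Suppose that $p\mid|\Gamma|$, and let $T$ be a set of tame primes $\ell\ne z$ with $\varphi(\tau_\ell)=\gamma_e$ and $\chi(\sigma_\ell)=1$.
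\begin{enumerate}
\item We have $\rk\Cl_e(K)\ge\rk H_\chi-O(1+\dim S'_T)$.
\item Suppose that $S'_T=0$. If $m=1$, suppose also that every $(\gamma,\gamma')\in\Gamma_p^2$ with $\gamma\ne1$ is the $p$-part of $(\varphi(\tau_\ell),\varphi(\sigma_\ell))$ for some tame $\ell$. Then $\Cl_e(K)\simeq H_\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cC=\Hom_\Gamma(\Cl(K),W)$, so that $\Cl_e(K)\simeq\iota\cC$. Let $\cC_Q$ be the preimage of $\cC$ in $H^1(Q,W)$. The restriction map $\cC_Q\to\cC$ has kernel $H^1(\Gamma,W)$, and its cokernel embeds in $H^2(\Gamma,W)$. These groups are finite, and they vanish if $m>1$.

At a finite prime $\ell$, a class in $\cC_Q$ is inflated from the abelian group $\cG_\ell/(\cT_\ell\cap G_K)$. If $\chi(\cG_\ell)\ne1$, it is killed by $\chi(g_\ell)-1$. Otherwise it is a homomorphism, and its restriction to inertia is killed by the exponent of $\ker\chi_e$. Both elements divide $\iota$. So $\iota\cC_Q\subset\Sel(W)\subset\cC_Q$, which proves the first sentence.

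Suppose that $S'_T=0$, and let $c_0\in S(W)$. We construct $c_j\in S^T(W)$ with $\pi c_{j+1}=c_j$ for as long as $\pi^{j+1}\mid\iota$. At $\ell\in T$, finite cocycles are divisible, so $c_j$ is the sum of a finite cocycle and a cocycle with values in $W[\pi^j]$. Now $\cG_\ell$ acts trivially on $W[\iota]$, and $\iota$ divides $|\ell|-1$. Hence the cocycles $\cG_\ell\to W[\iota]$ form a module isomorphic to $W[\iota]^2$. So $c_j$ is locally divisible by $\pi$, and Lemma~\ref{lift} gives $c_{j+1}$. The last $c_j$ is unramified over $K$, because $|\gamma_e|$ kills $W[\iota]$. Therefore $\iota\cC_Q=\Sel(W)$.

For (1), add to $T$ a set $T'$ of at most $\dim S'_T$ unramified tame primes, so that $S'_{T\cup T'}=0$. Run the same construction with the groups $\{c\in S^{T\cup T'}(W):\pi^jc\in S(W)\}$. Local divisibility at $T'$ at each step, and unramifiedness at $T'$ at the end, define subgroups of index $p^{O(|T'|)}$. So $\iota\cC_Q$ has index $p^{O(|T'|)}$ in $\Sel(W)$, and (1) follows.

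For (2) we may assume that $m=1$. We must show that restriction is injective on $\Sel(W)$ and maps $\cC_Q$ onto $\cC$. Choose $\gamma_0\in\Gamma_p$ such that $\chi_e(\gamma_0)$ has order $p^n$. A class in $\Sel(W)\cap H^1(\Gamma,W)$ has a representative vanishing at $\gamma_0$. By hypothesis it is a coboundary on each $\langle\gamma,\gamma_0\rangle$ with $\gamma\in\Gamma_p$. Since $W^{\gamma_0}=W^\Gamma$, it vanishes on $\Gamma_p$, and the class is zero.

An element of $\cC$ defines an unramified extension of $K$, and so an extension $\mathcal E$ of $\Gamma$ by $W$. It comes from $\cC_Q$ if $\mathcal E$ splits over $\Gamma_p$. The decomposition groups show that each pair $(\gamma,\gamma')\in\Gamma_p^2$ has commuting lifts to $\mathcal E$, the first of order $|\gamma|$. All lifts of $\gamma_0$ are conjugate under $W$. So if we fix one, $\tilde\gamma_0$, every $\gamma\in\Gamma_p$ has a lift of order $|\gamma|$ that centralizes $\tilde\gamma_0$. The part of this centralizer above $\Gamma_p$ is generated by $\tilde\gamma_0$ and elements above $\Gamma_p\cap\ker\chi_e$. The latter commute with each other, since their commutators do not depend on the lifts. So this group is abelian, and lifting a basis of $\Gamma_p$ gives a splitting.
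\end{proof}

\section{Preparation for counting}\label{s3}

Put $\cL=\log X$. We fix the module $M$, or the order $k$, of the moment to be computed. The constants $C,\delta>0$ may change from line to line. They, and the implied constants in exponents of $\cL$, depend only on $\Gamma,p,M,k$. We then fix $\epsilon>0$ sufficiently small in terms of the same data. Other implied constants may depend on $q$ and $\epsilon$. An event is \emph{rare} if its probability is $O(\cL^{-\delta})$. A quantity is \emph{negligible} if it is $O(\cL^{-j})$ for every $j$.

By class field theory, an element of $\cA(X)$ is given by its restrictions $\varphi_\ell$ to the local unit groups. These are subject to two conditions: their images generate $\Gamma$, and their product is trivial on the roots of unity of $Q$. Let $a_\ell$ be the number of nontrivial choices of $\varphi_\ell$.

\begin{lemma}\label{mean}
We have $\#\cA(X)\asymp X\cL^{-1}\prod_{|\ell|\le X}(1+a_\ell/|\ell|)$. If $0\le f\le t$, then
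\[
\E_X\prod_{\varphi_\ell\ne1}f(\ell,\varphi_\ell)\ll_t\exp\Bigl(\sum_{|\ell|\le X}\sum_{\varphi_\ell\ne1}\frac{f(\ell,\varphi_\ell)-1}{|\ell|}\Bigr).
\]
\end{lemma}

\begin{proof}
The upper bounds for the sums are the standard estimate for nonnegative multiplicative functions supported on squarefree ideals and bounded at primes. For the lower bound, count tuples $(\varphi_\ell)$ supported on an ideal of norm at most $X^{1/3}$ and one prime with $|\ell|>X^{1/2}$ and $|\ell|\equiv1\pmod N$. The two conditions can then be arranged by altering the tuple at a fixed finite set of primes.
\end{proof}

\begin{lemma}\label{cheb}
Fix $d$. Let $B=B(X)$ tend to infinity sufficiently slowly, and put $y=\exp(\cL^{1/B})$. One can cover the primes of norm in $(y,X]$ by disjoint \emph{cells}, choose the $\sigma_\ell$, and declare a negligible proportion of $\cA(X)$ \emph{bad}, so that the following hold.
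\begin{enumerate}
\item Each cell has at least $y^{1/2}$ primes and satisfies $\sum1/|\ell|\le\cL^{-B}$. The norms in a cell agree up to a factor $1+\cL^{-B}$, and they are equal if $Q=\F_q(t)$.
\item Suppose that $\varphi$ and $\varphi'$ are not bad. Let $E/Q$ be Galois of degree at most $d$, tame if $Q=\F_q(t)$, and unramified outside $N\infty$ and the primes ramified in $\varphi$ or $\varphi'$. As $\ell$ runs over a cell, $\sigma_\ell$ is equidistributed with negligible error in $\Gal(E/Q)$ if $Q=\Q$, and in a coset of the geometric Galois group if $Q=\F_q(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat Frobenius conjugacy classes. Over $\F_q(t)$ the field $E$ has genus $O(\cL)$. Weil's theorem gives equidistribution among the primes of each degree, and no $\varphi$ is bad.

Let $Q=\Q$. For fixed $B$, the effective Chebotarev theorem \cite{LO}, together with the theorems of Stark \cite{Stark} and Siegel on exceptional zeros, counts the primes up to $Y\ge y$ in each class with error $O_B(Y\cL^{-4B})$, provided that $\rDisc E\le\cL^B$. Let $B$ grow so slowly that this error is at most $Y\cL^{-3B}$.

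For larger fields we use \cite[Theorem 1.9]{LOS}. Since $|\operatorname{Disc}E|\ll_d(\rDisc E)^d$, it gives the following. There is a set of Galois fields of degree at most $d$, with $O(Y^{1/10})$ members satisfying $\rDisc E\le Y$, outside which every nontrivial faithful irreducible character $\psi$ satisfies
\[
\sum_{\ell\le Y}\psi(\sigma_\ell)\ll Y\exp(-\delta\sqrt{\log Y})\qquad\text{for }Y\ge(\log|\operatorname{Disc}E|)^C.
\]
Call $K$ bad if $\gcd(b,N\rDisc K)\ge b^{1/2}$ for some $b=\rDisc E>\cL^B$ with $E$ in this set. A squarefree integer $b'$ divides $\rDisc K$ with probability $\ll\cL^C(b')^{-1+o(1)}$. So the bad fields have probability $O(\cL^{C-B/3})$. In the situation of (2), every Galois subfield of $E$ is covered by one of the two estimates. Hence the classes are equidistributed in the intervals $(Y,(1+\cL^{-B})Y]$, which we take as cells.

Finally, choose the embeddings $\overline Q\to\overline{Q_\ell}$ independently at random. Over $\F_q(t)$, also divide the primes of each degree at random into $\lceil2\cL^B\rceil$ cells. There are $X^{O(1)}$ pairs consisting of a field $E$ and a cell. By Hoeffding's inequality, the conclusion fails for a given pair with probability $O(\exp(-y^\delta))$. So some choice works for all pairs.
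\end{proof}

We take $d$ larger than the degrees of all auxiliary fields used below.

A ramified prime $\ell$ is \emph{free} if $|\ell|>y$ and $\theta$ is unramified at $\ell$. Its \emph{type} is the pair $(\varphi(\tau_\ell),\sigma_\ell|_{L(\mu_N)})$. Suppose that no two ramified primes share a cell. The \emph{box} of $\varphi$ is the product set obtained by letting each free prime vary in its cell with its type fixed, while all other $\varphi_\ell$ are kept. The cell and the type determine the restriction of $\varphi_\ell$ to the roots of unity of $Q$. So all members of a box are totally real $\Gamma$-extensions. They have the same $\theta$ and the same $h(K)$.

Let $\omega_0$ be the number of ramified primes of norm at most $y$. A box is \emph{regular} if it lies in $\cA(X)$, a proportion at most $\cL^{-B/10}$ of its members is bad, and
\[
\omega\le C\log\cL,\qquad\omega_0\le\epsilon\log\cL,\qquad h(K)\le\cL^\epsilon.
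\]
A regular box is \emph{typical} if $L\cap Q(\mu_N)=Q$ and it has at least $\delta\log\cL$ free primes of each type $(\gamma,g)$ with $1\ne\gamma\in\Gamma_p$ and $g\in\Gal(L(\mu_N)/Q(\mu_{|\gamma|}))$.

\begin{lemma}\label{boxes}
Given $j$, we can choose $C$ so that the fields with $h(K)\le\cL^\epsilon$ that lie in no regular box have probability $O(\cL^{-j})$. Lying in a regular box that is not typical is a rare event.
\end{lemma}

\begin{proof}
Two ramified primes share a cell with probability $O(\cL^{C-B})$. A box can leave $\cA(X)$ only if $Q=\Q$ and $\rDisc K>(1-\cL^{2-B})X$, and this has negligible probability by Cauchy--Schwarz. For fixed $t>1$, Lemma~\ref{mean} gives $\E_Xt^\omega\ll\cL^{O(t)}$ and $\E_Xt^{\omega_0}=\cL^{o(1)}$. The first assertion now follows from Markov's inequality.

Apply Lemma~\ref{mean} with $f=1/2$ at the primes of norm above $y$ with given $\varphi(\tau_\ell)$ and given compatible Frobenius in $Q(\mu_N)$, and with $f=1$ elsewhere. Outside a rare event there are $\gg\log\cL$ ramified primes of each such kind. In particular some tame prime is totally ramified in $L$, so $L\cap Q(\mu_N)=Q$. Now let the free primes vary in their cells with only these data fixed. By Lemma~\ref{cheb} their Frobenius elements in $L$ are independent and almost uniform, and Chernoff's inequality completes the proof.
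\end{proof}

Let $G_0$ be the absolute Galois group of $L(\mu_N)$ if $Q=\Q$, and of $L\overline\F_q$ otherwise. In a regular box, Lemma~\ref{cheb} equidistributes the Frobenius element of each free prime in a coset of $G_0$. We discard the negligible set of bad choices without further comment.

For a free prime $\ell$, let $\gamma$ be the $p$-part of $\varphi(\tau_\ell)$. Let $\varphi^\ell:G_Q\to\langle\gamma\rangle$ be the character that is unramified outside $\ell\infty$, sends $\tau_\ell$ to $\gamma$, and is trivial on $\cG_\infty$ if $p$ is odd. With $\chi^\ell=\chi_e\circ\varphi^\ell$, we have
\begin{equation}\label{factor}
\chi=\chi_*\prod_{\ell\text{ free}}\chi^\ell,
\end{equation}
where $\chi_*$ is constant on the box.

\begin{lemma}\label{decouple}
In a regular box, fix all free primes except one, $z$, and put $\gamma=\varphi^z(\tau_z)$. Let $V$ consist of the other ramified primes and the primes dividing $N$. Up to negligible total variation, $(\varphi^z(\operatorname{Frob}_\ell))_{\ell\in V}$ is uniform in $\langle\gamma\rangle^V$, except that for $p=2$ the coordinates at $\ell\mid N$ are confined to cosets of $\langle\gamma^2\rangle$ determined by the type of $z$.

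For odd $p$ this vector is also independent of the image of $\sigma_z$ in the maximal elementary abelian $p$-extension of $Q$ unramified outside $V\cup\{\infty\}$.
\end{lemma}

\begin{proof}
The groups involved have order $\cL^{O(1)}$, so it suffices to estimate characters. A character of $\langle\gamma\rangle^V$, evaluated at our vector, is the Kummer symbol of $\sigma_z$ on a $|\gamma|$th root of some product $b$ of positive or monic primes in $V$.

For odd $p$ we have $\mu_p\not\subset Q$, so $b$ is a $|\gamma|$th power in $Q^{\rm ab}$ only if it is one in $Q$. A nontrivial symbol therefore has mean zero on each coset of $[G_Q,G_Q]$. For $p=2$ and $\gamma\neq 1$, the number $b$ is a $|\gamma|$th power in $\Q(\mu_N)$ exactly when $b\in b_0^{|\gamma|/2}\Q^{\times|\gamma|}$ for some $b_0\mid N$. Now apply Lemma~\ref{cheb}.
\end{proof}

\section{Moments modulo $\pi$}\label{s4}

In this section and the next, probabilities and expectations are taken in one box. We assume $n\ge1$, except in Proposition~\ref{generic}.

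\subsection{A matrix presentation}

In a typical box, choose as base prime a free prime $z$ such that $\chi(\tau_z)$ has order $p^n$, and such that $\theta(\sigma_z)\ne1$ if $m>1$. The conditions defining $S(A)$ away from $z$ are determined by the \emph{local data}. These are the restrictions of $\chi$ at the ramified primes of norm at most $y$, and the values $\chi(\sigma_\ell)$ at the free primes $\ell\ne z$.

By Lemma~\ref{decouple} we may assume, with negligible error, that the local data are independent of the free primes, and that the $p$-parts of the $\chi(\sigma_\ell)$ are independent and uniform. The prime $z$ enters the Selmer conditions in another way only if $m=1$ and $p$ is odd. It then does so through the condition $c(\sigma_z)=0$, which is covered by the last sentence of that lemma.

Fix $z$ and the local data. Let $\ell_1,\dots,\ell_r$ be the active free primes other than $z$. They vary independently in sets $P_1,\dots,P_r$, and their defects are $c(\sigma_{\ell_i})-\lambda_ic(\tau_{\ell_i})$ for fixed $\lambda_i\in\F_p$. Let $Z$ be the set of indices for which $\chi(\tau_{\ell_i})$ has order $p^n$; we also use $Z$ for the corresponding primes. Membership in $Z$ depends only on the type, and $|Z|\gg\log\cL$.

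Replace the conditions at the $\ell_i$ by unramified conditions. This gives a Selmer group $S_0$ and a dual Selmer group $S'_0$ that do not depend on the $\ell_i$. Their dimensions are $s$ and $s+1$, where $s=O(\epsilon\log\cL)$. Put $P=\bigcup P_i$, and let $S_0^P$ be the group obtained by dropping the conditions at $P$. There is an exact sequence
\[
0\to S_0\to S_0^P\xrightarrow{\ c\mapsto(c(\tau_x))_x\ }\F^P\to\Hom_\F(S'_0,\F),
\]
whose last map sends $v$ to $b\mapsto\sum_xv_xb(\sigma_x)$. Choose a linear map $v\mapsto\sum_xv_xc_x$ from $\F^P$ to $S_0^P$ that is a section on the image of $S_0^P$. For bases $(c_\alpha)$ of $S_0$ and $(b_\beta)$ of $S'_0$, put
\[
\bN=\begin{pmatrix}\bM&\bC\\ \bB&0\end{pmatrix},\qquad
\bM_{ij}=c_{\ell_j}(\sigma_{\ell_i})-\lambda_i1_{i=j},\quad
\bC_{i\alpha}=c_\alpha(\sigma_{\ell_i}),\quad
\bB_{\beta j}=b_\beta(\sigma_{\ell_j}).
\]
The vectors $(v,v^0)$ with $\bB v=0$ parametrize $S^{\{\ell_1,\dots,\ell_r\}}(A)$. We have $v_i=c(\tau_{\ell_i})$, and the $i$th row of $\bN$ computes $\df_{\ell_i}(c)$. In particular $S(A)=\ker\bN$.

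Let $\bU$ be an independent uniform $r\times r$ matrix over $\F$ with zero diagonal, taken symmetric if $p=2$. By \emph{the model} we mean $\bN$ with $\bM$ replaced by $\bM+\bU$.

\begin{lemma}\label{model}
The probability that the entries of $\bN$ satisfy a given system of linear equations, while each $\ell_i$ lies in a given subset of $P_i$, differs negligibly from the same probability in the model.
\end{lemma}

\begin{proof}
Let $\psi$ be a nontrivial additive character of $\F$. The probability is an average of Fourier coefficients. Write $t_{ij}$ for the frequency attached to $\bM_{ij}$. Adding $\bU$ kills the coefficients for which some pair $i\ne j$ has $(t_{ij},t_{ji})\ne0$, or $t_{ij}\ne t_{ji}$ if $p=2$. It leaves the others unchanged. So it suffices to show that
\[
\E_{x\in P_i,\,x'\in P_j}\ \alpha(x)\beta(x')\,\psi\bigl(t_{ij}c_{x'}(\sigma_x)+t_{ji}c_x(\sigma_{x'})\bigr)
\]
is negligible for such a pair, whenever $|\alpha|,|\beta|\le1$.

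Divide $P_i$ and $P_j$ into $\cL^{O(\epsilon)}$ classes according to the values of $S_0$ and $S'_0$ at Frobenius, and restrict to one class in each. Cauchy--Schwarz removes $\beta$ and replaces $x$ by two primes $x_1,x_2$ of one class, which we may take to be distinct. Put $c=c_{x_1}-c_{x_2}$. By Poitou--Tate duality there is also a class $b\in H^1(Q,A')$ that satisfies the conditions of $S'_0$ outside $\{x_1,x_2\}$ and has $b(\tau_{x_1})=1=-b(\tau_{x_2})$.

For $x',x''$ in one class, reciprocity for $(c_{x'}-c_{x''})\cup b$ involves only the primes $x_1,x_2,x',x''$. It shows that $c_{x'}(\sigma_{x_1})-c_{x'}(\sigma_{x_2})$ equals $\pm b(\sigma_{x'})$ plus a constant on the class. Expand the indicator function of the class in characters. We are left with means of $\psi(c'(\sigma_{x'})+b'(\sigma_{x'}))$ over $P_j$, where $c'\in t_{ji}c+S_0$ and $b'\in\pm t_{ij}b+S'_0$.

If $p=2$, then $c'+b'$ is a character ramified at $x_1$. If $p$ is odd, one of $c',b'$ is ramified at $x_1$. The image of $G_0$ in $A\oplus A'$ is then a nonzero submodule, so it contains one of the two summands. In both cases $\psi(c'+b')$ is a nontrivial character of $G_0$, and Lemma~\ref{cheb} applies.
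\end{proof}

There are $\cL^{O(1)}$ vectors of length $r+s+1$. So the expected number of tuples of left and right kernel vectors, of bounded length and with any prescribed property, may be computed in the model.

\subsection{Computation in the model}

For odd $p$ and exceptional $e$, let $\Omega$ be the event that the order $p$ character $\psi_p$ of conductor $p^2$ is finite at $p$. In all other cases let $\Omega$ be empty.

\begin{proposition}\label{first}
Fix $k\ge1$. In every regular box, $\E\,|\F|^{k\rk H_\chi}\ll\cL^{O(\epsilon)}$. In a typical box the following hold, where in (1) and (2) we exclude the case that $p=2$ and $e$ is exceptional.
\begin{enumerate}
\item We have $\E\,\#\Sur(H_\chi,\F^k)=|\F|^{-k}\bigl(1+\PP(\Omega)\,p(p^k-1)\bigr)+O(\cL^{-\delta})$.
\item Outside a rare event, $S'_Z=0$ and the following is true. Let $S_1\subset S(A)$ and $0\ne U\subset\F^Z$ be subspaces of dimension at most $k$, such that $U$ annihilates the defect vectors of $S^Z(A)$. Among the indices $i\in Z$ with $c(\tau_{\ell_i})=0$ for all $c\in S_1$, there are $k$ at which $U$ vanishes and one at which it does not.
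\item If $p=2$ and $e$ is exceptional, then $2^{k(k-3)/2}-o(1)\le\E\,\#\Sur(H_\chi,\F_2^k)\le O_k(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Upper bounds.} Let $v$ and $u$ be matrices of sizes $r\times k$ and $r\times l$, each with independent columns. If $p=2$, assume that all $k+l$ columns are independent. These ranks are attained on a set $J$ of at most $k+l$ rows. Using only the entries of $\bU$ with exactly one index in $J$, we see that
\begin{equation}\label{atom}
(\bU v,\bU^tu)\text{ takes each value with probability }O(|\F|^{-(k+l)r}).
\end{equation}
Hence $|\ker(\bM+\bU)|$ has bounded moments, and the kernel of the model has moments $O(\cL^{O(\epsilon)})$. By Cauchy--Schwarz, rare events in the model may be ignored when we count kernel vectors.

The same argument works in any regular box. If no free prime is ramified in $\chi$, then $\rk H_\chi=O(\epsilon\log\cL)$. Otherwise take $z$ free with $\chi(\tau_z)$ of maximal order. Replace the finite conditions at $z$ and at primes of norm at most $y$ by unramified ones, which changes the dimension by $O(\epsilon\log\cL)$. By Lemma~\ref{decouple}, the other $\chi(\sigma_\ell)$ are independent and uniform in the cosets $\chi_*(\sigma_\ell)\langle\chi(\tau_z)\rangle$. Divide the box into $\cL^{O(1)}$ product sets on which all $\chi_*(\sigma_\ell)$ are fixed. The proof of Lemma~\ref{model} applies on each of them, and gives the first assertion.

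\emph{The blocks $\bB$ and $\bC$.} Now let the box be typical. Outside a rare event, each of the types $(\gamma,g)$ in the definition of a typical box with $\chi_e(\gamma)\ne1$ and $\theta(g)=1$ occurs $\gg\log\cL$ times among the $\ell_i$. A class in $S_0$ or $S'_0$ that is nonzero on $G_0$ vanishes at every $\sigma_{\ell_i}$ with probability at most $(2/3)^r$. There are $\cL^{O(\epsilon)}$ classes. So outside a rare event $\ker\bC$ and $\ker\bB^t$ consist of classes inflated from the abelian group $G_Q/G_0$.

Such a class is zero if the module has nontrivial action. Over $\F_q(t)$, the condition at $\infty$ excludes the constant characters. What remains is $Q=\Q$, $m=1$ and a character of conductor dividing $N$. It vanishes at all $\sigma_{\ell_i}$ exactly when its conductor divides $|\gamma|$ for every $\gamma\in\Gamma_p\setminus\ker\chi_e$. This forces it to be zero unless $e$ is exceptional.

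If $e$ is exceptional and $p$ is odd, the character is a multiple of $\psi_p$. Every prime other than $p$ that is ramified in $\chi$ is then $1$ modulo $p^2$, so $\psi_p\in S_0$ exactly on $\Omega$. Thus in (1) and (2) we may assume that $\bB$ has rank $s+1$, and that $t=\dim\ker\bC$ is the indicator function of $\Omega$. In (3) both kernels have dimension at most $2$.

\emph{Proof of (1) for odd $p$.} Change the basis of $S_0$ and delete the zero column if $t=1$. A kernel vector $(v,v^0)$ of the reduced matrix is then determined by $v$, and likewise on the left. Call a matrix with $r$ rows and boundedly many columns \emph{rich} if every possible row occurs at least $k+2$ times among the rows indexed by $Z$. All but a proportion $O(\cL^{-\delta})$ of matrices are rich. So by \eqref{atom}, the independent $k$-tuples of kernel vectors for which $v$ is not rich have expected number $O(\cL^{O(\epsilon)-\delta})$.

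For rich $v$ the matrix $\bU v$ is uniform. Hence the expected number of independent $k$-tuples in the reduced kernel is, up to $O(\cL^{-\delta})$,
\begin{equation}\label{count}
|\F|^{-kr}\,|\F|^{k(r-s-1)}\,|\F|^{k(s-t)}=|\F|^{-k(1+t)}.
\end{equation}
If $t=1$, an independent $k$-tuple in the full kernel projects to a tuple of rank $k$ or $k-1$ in the reduced kernel. The expected number is therefore
\[
p^k\cdot p^{-2k}+\frac{p^k-1}{p-1}(p^k-p^{k-1})\,p^{-2(k-1)}=p^{-k}\bigl(1+p(p^k-1)\bigr).
\]

\emph{Proof of (1) for $p=2$.} If $v$ has rank $k$, the annihilator of the set of values of $\bU v$ consists of the $u$ for which $uv^t$ is symmetric. These are the matrices $v\Lambda$ with $\Lambda$ symmetric of size $k$. So if $\bB v=0$, the columns of $(v,v^0)$ lie in the kernel with probability
\begin{equation}\label{gauss}
2^{-kr}\sum_{\Lambda=\Lambda^t}(-1)^{\tr(\Lambda v^t(\bM v+\bC v^0))}.
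\end{equation}
The term $\Lambda=0$ gives \eqref{count} with $t=0$.

On a subspace of $\F_2^r$ of codimension $O(\epsilon\log\cL)$, the class $\sum v_jc_{\ell_j}$ is the corresponding product of Legendre symbols modulo the $\ell_j$. As $e$ is not exceptional, $\gg\log\cL$ of the $\ell_j$ are $3$ modulo $4$. Quadratic reciprocity now gives
\begin{equation}\label{asym}
\operatorname{rank}(\bM+\bM^t)\ge\delta\log\cL.
\end{equation}
For $\Lambda\ne0$, the exponent in \eqref{gauss} is a quadratic function of $v$ with polar form $\Lambda\otimes(\bM+\bM^t)$. This form has rank $\gg\log\cL$ on $(\ker\bB)^k$. So these terms contribute $O(\cL^{-\delta})$ after summation.

\emph{Proof of (2).} By \eqref{atom}, outside a rare event in the model the matrix $(v,u)$ is rich for all independent tuples of at most $k$ right and at most $k$ left kernel vectors of the reduced matrix. For $p=2$ we must also exclude a nonzero $v$ that occurs in both a right and a left kernel vector. Such a $v$ satisfies $(\bM+\bM^t)v\in\operatorname{im}\bC+\operatorname{im}\bB^t$. By \eqref{asym} it lies in a fixed subspace of codimension $\gg\log\cL$, so by \eqref{atom} its existence is rare.

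The group $S^Z(A)$ is the kernel of the rows of $\bN$ outside $Z$. So the elements of $U$ are restrictions of left kernel vectors, and richness supplies the required indices. Richness also shows that no nonzero left kernel vector vanishes on $Z$. Then $\dim S^Z(A)=|Z|-1$, and $S'_Z=0$ by \eqref{wiles}. Each failure of (2) is witnessed by a bounded tuple of kernel vectors. The expected number of witnesses is $O(\cL^{-\delta})$ in the model, and hence also in the box.

\emph{Proof of (3).} Here $\chi_e$ is trivial on $\Gamma[2]$, so every local component of $\chi$ is trivial on $-1$. The same is then true of $\eta_\ell\bmod\pi$. Thus each local condition defining $S_0$ is isotropic for the Hilbert symbol. All $\ell_i$ are $1$ modulo $4$, so reciprocity shows that $v^t(\bM v+\bC v^0)$ is symmetric when $\bB v=0$. Each of the $2^{k(k-1)/2}$ matrices $\Lambda$ with zero diagonal therefore contributes $1$ to the sum in \eqref{gauss}.

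Given the set of active indices, the $\lambda_i$ are independent and uniform. Averaging over them kills the other terms, since $v$ has rank $k$. The expected number of $k$-tuples for which $v$ has rank $k$ is thus the mean of $2^{k(k-1)/2+k(s-\operatorname{rank}\bB)}$, up to $o(1)$. Since $s-1\le\operatorname{rank}\bB\le s+1$ and $\dim\ker\bC\le2$, both bounds follow.
\end{proof}

\begin{proposition}\label{generic}
Let $p\mid|\Gamma|$ and $n\ge0$. In a typical box we have $\Cl_e(K)\simeq H_\chi$ outside a rare event, unless $p=2$ and $e$ is exceptional. In that case $\rk\Cl_e(K)\ge\rk H_\chi-O_\Gamma(1)$ outside a rare event.
\end{proposition}

\begin{proof}
If $n=0$, take any free $z$ with $\theta(\sigma_z)\ne1$ as base prime. We check the hypotheses of Proposition~\ref{compare}. Apply Lemma~\ref{decouple} to free primes whose inertia generators form a basis of $\Gamma_p$. The $p$-parts of $\varphi(\sigma_\ell)$ at the other free primes are then independent and uniform. So every pair $(\gamma,\gamma')$ occurs outside a rare event.

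Let $T$ be the set of free primes $\ell\ne z$ with $\varphi(\tau_\ell)=\gamma_e$ and $\chi(\sigma_\ell)=1$. If $\chi_e(\gamma_e)\ne1$, then $\chi_e$ is nontrivial on $\Gamma[p]$, so $e$ is not exceptional. Indeed, otherwise $\gamma_e$ has order at least $p^2$, and we could and do replace it by an element of $\ker\chi_e$ with the same ideal. In this case $T$ is a set of active primes determined by the local data, and $|T|\gg\log\cL$ outside a rare event. The proof of Proposition~\ref{first}(2), with $T$ in place of $Z$, gives $S'_T=0$.

If $\chi_e(\gamma_e)=1$, vary only the primes of type $(\gamma_e,1)$. This leaves $\chi$ and $S'$ fixed. If $b\in S'$ is nonzero on $G_0\cap\ker\chi$, each such prime has $\chi(\sigma_\ell)=1$ and $b(\sigma_\ell)\ne0$ with probability at least $\delta$. Since $\E|S'|\ll\cL^{O(\epsilon)}$, outside a rare event no such $b$ lies in $S'_T$.

The remaining classes are inflated from an abelian group, so they vanish for odd $p$. For $p=2$ they are characters of $\Gal(\Q(\chi,\mu_N)/\Q)$, where $\Q(\chi)$ is the field cut out by $\chi$, and they span a space of bounded dimension. Being unramified at $z$, they are unramified at all free primes, and so they lie in $S'_Z$. If $e$ is not exceptional, Proposition~\ref{first}(2) applies.
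\end{proof}

\section{Moments modulo higher powers of $\pi$}\label{s5}

Fix a typical box, with $n\ge1$, and exclude the case that $p=2$ and $e$ is exceptional.

\begin{proposition}\label{higher}
Let $D\ge1$, and let $M$ be a finite $R$-module with $\pi^{D+1}M=0$ and $M_0:=\pi^DM\ne0$. Then
\[
\E\,\#\Sur(H_\chi,M)=|M_0|^{-1}\,\E\,\#\Sur(H_\chi,M/M_0)+O(\cL^{-\delta}).
\]
\end{proposition}

Let $\widetilde S$ be the set of $c\in S^Z(M)$ whose defects lie in $M_0$ and whose image in $S(M/M_0)$ is a surjection. Detecting the vanishing of the defects with characters gives
\begin{equation}\label{poisson}
\#\Sur(H_\chi,M)=|M_0|^{-|Z|}\sum_{u,v}\Theta(u,v),\qquad
\Theta(u,v)=\sum_{\substack{c\in\widetilde S\\ c(\tau_{\ell_i})\equiv v_i\ (i\in Z)}}\ \prod_{i\in Z}u_i(\df_{\ell_i}(c)),
\end{equation}
where $u\in\Hom(M_0,\mathbb C^\times)^Z$ and $v\in(M/\pi M)^Z$.

\begin{lemma}\label{cube}
Suppose that $u_i=1$ and $v_i=0$ for $D$ indices, and that $u_i\ne1$ and $v_i=0$ for one further index. Then $\E\,\Theta(u,v)$ is negligible.
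\end{lemma}

\begin{proof}
Call the first indices $1,\dots,D$ and the further index $0$. Fix all other free primes, and let $\bx=(x_0,\dots,x_D)$ vary in the grid $P_0\times\dots\times P_D$. Let $V$ consist of the fixed ramified primes, the primes dividing $N$, and $\infty$. By \eqref{factor}, the character $\chi=\chi_\bx$ is a fixed character times $\prod_i\chi^{x_i}$. Here $\chi^{x_i}\equiv1\pmod\pi$, and $\pi_i=\chi^{x_i}(\tau_{x_i})-1$ is a uniformizer depending only on $i$.

\emph{Step 1: fixing the values of the cocycle.}
The cocycles $G_Q\to A$ that are unramified outside $V$ form a space of dimension $O(\log\cL)$. Choose a set $\Sigma\subset G_Q$ of size $O(\log\cL)$ on which no nonzero such cocycle vanishes identically. Include in $\Sigma$ topological generators of $\cG_\ell$ for each $\ell\in V$, or of its tame quotient if $\ell\nmid N$. Then:
\begin{itemize}
\item[$(\ast)$] A cocycle with values in a finite $R[G_Q]$-module whose composition factors are all $A$ is zero if it vanishes on $\Sigma$ and on $\cT_\ell$ for all $\ell\notin V$.
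\end{itemize}
Indeed, its values span a submodule, and we may project to a simple quotient of that submodule.

Split the sum according to the values $\chi^{x_i}(g)$ and $c(g)$ for $g\in\Sigma$, and the values $w_i=c(\tau_{x_i})\in\pi M$. There are $\cL^{O(1)}$ choices. Each choice determines $c$ on $\cG_\ell$ for $\ell\in V$, and so the conditions and defects there. By $(\ast)$ it also determines $\bar c=c\bmod\pi$, and we may assume that $\bar c(G_L)=M/\pi M$. Subtracting a fixed coboundary, which changes neither the defects nor $\bar c|_{G_L}$, we may assume that $w_0=0$.

Let $Y$ be the set of $\bx$ for which there is a $\chi_\bx$-cocycle $c_\bx:G_Q\to M$ that is unramified outside $V\cup\{x_0,\dots,x_D\}$ and has the chosen values on $\Sigma$ and at the $\tau_{x_i}$. It is unique by $(\ast)$. We may assume that $Y\ne\emptyset$. Extend $u_0$ to a character $\xi$ of $M$. It suffices to show that
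\begin{equation}\label{target}
\E_\bx\ 1_Y(\bx)\,\xi\bigl(c_\bx(\sigma_{x_0})\bigr)\prod_{i=0}^D\alpha_i(x_i)\,1\bigl[\df_{x_i}(c_\bx)\in M_0\bigr]
\end{equation}
is negligible whenever $|\alpha_i|\le1$.

\emph{Step 2: the cocycles are polynomial in $\bx$.}
Let $\cF$ be the module of functions from the grid to $M$ of the form
\[
F(\bx)=\sum_{I\subset\{0,\dots,D\}}F_I\bigl((x_i)_{i\in I}\bigr),\qquad F_I\text{ with values in }\pi^{|I|}M.
\]
Only sets with $|I|\le D$ contribute. Let $g\in G_Q$ act by multiplication by the function $\bx\mapsto\chi_\bx(g)$. This preserves $\cF$, since $\chi^{x_i}(g)-1$ depends only on $x_i$ and lies in $\pi R$. Let $\cK\subset\cF$ be the submodule of functions vanishing on $Y$, so that $\cF/\cK\subset M^Y$.

Consider the cocycle $\bc=(c_\bx)_{\bx\in Y}$ with values in $M^Y$. Its values on $\Sigma$ are constant functions. For $x\in P_i$, its value at $\tau_x$ is $1_{x_i=x}w_i$, which comes from $\cF$ because $w_i\in\pi M$. Applying $(\ast)$ to $M^Y/(\cF/\cK)$, we find that $\bc$ takes all its values in $\cF/\cK$.

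If every element of $\cK$ vanishes at a point $\bx$, evaluation at $\bx$ turns $\bc$ into a cocycle with the chosen values, so $\bx\in Y$. Hence $Y$ is exactly the common zero set of $\cK$.

\emph{Step 3: removing the indicator functions.}
Say that a function on the grid has \emph{lower order} if it is an average of products of functions that are bounded by $1$ and each omit at least one variable. Products of such functions have lower order. By Step 2,
\[
1_Y(\bx)=\prod_{\xi'\in\Hom(M,\mathbb C^\times)}\E_{F\in\cK}\,\xi'(F(\bx)),
\]
so $1_Y$ has lower order.

Write $w_i=\pi_iw_i'$. On $Y$ we have $\df_{x_i}(c_\bx)=c_\bx(\sigma_{x_i})-(\chi_\bx(\sigma_{x_i})-1)w_i'$. For each value of $x_i$, this is the value at $\bx$ of an element of $\cF$. Modulo $M_0$ it is therefore a sum of functions of $x_i$ and at most $D-1$ other variables. So each remaining indicator in \eqref{target} agrees on $Y$ with a function of lower order.

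For each $x\in P_0$, choose a lift $F_x\in\cF$ of $\bc(\sigma_x)$, uniformly and independently at random. For every such choice, \eqref{target} is the mean of $\xi(F_{x_0}(\bx))$ times a function of lower order.

Given pairs $x_i^0,x_i^1\in P_i$ for $1\le i\le D$, let $\Delta F$ be the alternating sum of $F$ over the cube $\{x_0\}\times\prod_{i\ge1}\{x_i^0,x_i^1\}$. Only $I=\{1,\dots,D\}$ contributes, so $\Delta F$ does not depend on $x_0$. Apply Cauchy--Schwarz once in each variable. The $2^{D+1}$th power of the absolute value of \eqref{target} is then at most
\begin{equation}\label{boxnorm}
\E_{(x_i^0,x_i^1)_{i\ge1}}\ \bigl|\E_{x\in P_0}\,\xi(\Delta F_x)\bigr|^2.
\end{equation}
We show that the mean of \eqref{boxnorm} over the lifts is negligible. We may assume that $x_i^0\ne x_i^1$ for all $i$.

\emph{Step 4: cancellation.}
If the character $\xi\circ\Delta$ is nontrivial on $\cK$, the variables $\xi(\Delta F_x)$ are independent with mean zero. The square in \eqref{boxnorm} then has mean $1/|P_0|$.

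Otherwise $f(g)=\xi(\Delta\bc(g))$ is a well-defined function on $G_Q$, and we must estimate the mean of $f(\sigma_x)$. Let $\cN$ be the largest $R[G_Q]$-submodule of $\cF$ on which $\xi\circ\Delta$ is trivial. It contains $\cK$. It also contains every function that vanishes on the cube for some one value of $x_0$. Hence $|\cF/\cN|\le|M|^{2^D}$.

Let $x\in\bigcup_iP_i$ be different from all $x_i^0$ and $x_i^1$. Taking $x_0\ne x$, we see that $\tau_x$ acts trivially on $\cF/\cN$ and that $\bc(\tau_x)$ maps to zero there. So $f$ factors through an extension of bounded degree that is unramified outside $V$ and the $x_i^0,x_i^1$. This extension is tame over $\F_q(t)$, and Lemma~\ref{cheb} applies to it.

For $g'\in[G_Q,G_Q]\subset G_0$ we have $f(g'g)=f(g')f(g)$. It remains to find such a $g'$ with $f(g')\ne1$. Put $t_i=\tau_{x_i^1}$, so that $t_i-1$ acts on $\cF$ as multiplication by $\pi_i1_{x_i=x_i^1}$. For $g\in G_L$ let $g'=[t_D,[\dots,[t_1,g]\dots]]$, where $[t,g]=tgt^{-1}g^{-1}$. The cocycle identity gives
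\[
\bc(g')=\prod_{i=2}^D(t_i-1)\cdot\bigl((t_1-1)\bc(g)-(g-1)\bc(t_1)\bigr).
\]
The function $(g-1)\bc(t_1)$ has values in $\pi^2M$, so its contribution vanishes. Therefore
\[
f(g')=\xi\bigl(\pm\pi_1\cdots\pi_D\,\bar c(g)\bigr).
\]
As $g$ runs over $G_L$, the argument of $\xi$ runs over $M_0$. Since $\xi|_{M_0}=u_0\ne1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{higher}]
There are $\cL^{O(1)}$ pairs $(u,v)$ in \eqref{poisson}, so those covered by Lemma~\ref{cube} contribute negligibly.

The lifts in $\widetilde S$ of a given surjection onto $M/M_0$ form a coset of $S^Z(M_0)$, if there are any, and they all have the same $v$. Their sum vanishes unless $u$ annihilates the defects of $S^Z(M_0)$. The number of such $u$ is $|M_0|^{|Z|}|S(M_0)|/|S^Z(M_0)|$. So any set of pairs contributes at most $|S(M_0)|\,\#\Sur(H_\chi,M/M_0)$ in absolute value. By Proposition~\ref{first} and Cauchy--Schwarz, we may ignore a rare event when summing the pairs not covered by the lemma.

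Assume then the conclusions of Proposition~\ref{first}(2), with $k\ge\max(D,\rk M)$. Take for $S_1$ the span of the components of $c\bmod\pi$, and for $U$ the span of the components of $u$. We find that every pair with $u\ne1$ and $\Theta(u,v)\ne0$ is covered by Lemma~\ref{cube}. For $u=1$, Lemma~\ref{lift} and \eqref{wiles} show that each surjection onto $M/M_0$ has exactly $|M_0|^{|Z|-1}$ lifts. This gives the main term.
\end{proof}

\section{Function field moments for characters of order prime to $p$}\label{s6}

The next proposition follows the method of \cite{LWZB,LL}. The only difference is that $p$ may divide $|\Gamma|$. We write $H_\theta$ for the module of Section~\ref{s2} attached to $\theta$, so that $h(K)=|H_\theta/pH_\theta|$.

\begin{proposition}\label{hurwitz}
Let $Q=\F_q(t)$ and $m>1$, and let $M$ be a finite $\Z_p[\theta_e]$-module. If $q>q_0(\Gamma,p,M)$, then $\E_X\#\Sur(H_\theta,M)\to1/|M|$. In particular $\E_Xh(K)^k=O(1)$ for $q>q_0(\Gamma,p,k)$.
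\end{proposition}

\begin{proof}
Let $G=M\rtimes\Gamma$, with $\Gamma$ acting through $\theta_e$, and let $\mathfrak c$ be the set of conjugates of elements of $\Gamma\setminus\{1\}$. This set generates $G$, its conjugacy classes correspond to the elements of $\Gamma\setminus\{1\}$, and $G^{\rm ab}=\Gamma$. The $\F_q$-points of the Hurwitz scheme $\Hur^d_{G,\mathfrak c}$ of \cite[\S11]{LWZB} are the surjections $G_Q\to G$ that are trivial on $\cG_\infty$, have inertia generated by elements of $\mathfrak c$, and have radical discriminant $q^d$. Each surjection $H_\theta\to M$ is represented by $|M|$ cocycles. So we must show that $\Hur_{G,\mathfrak c}$ and $\Hur_{\Gamma,\Gamma\setminus\{1\}}$ have asymptotically the same number of points with $q^d\le X$.

Decompose both schemes by the multidegree $(d_\gamma)_{\gamma\ne1}$. Points occur only if $\prod\gamma^{d_\gamma}=1$ and $d_{\gamma^q}=d_\gamma$. Let $b$ be the number of orbits of $q$th powering on $\Gamma\setminus\{1\}$. There are $O(d^{b-1})$ such multidegrees with sum $d$, and $O_{d_0}(d^{b-2})$ of them have an entry at most $d_0$. By Lemma~\ref{mean}, $\#\cA(q^d)\asymp q^dd^{b-1}$.

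By \cite[Theorems 1.4.1 and 1.4.2]{LL}, there are constants $I,J$ with two properties. The $i$th homology of the complex space of connected covers of the affine line does not change when an entry $d_\gamma>Ii+J$ is increased. If all entries exceed $Ii+J$, each component has the $i$th rational homology of the colored configuration space. A space with $d$ branch points has total Betti number at most $(2|G|)^d$, so the first property bounds the $i$th Betti number in each multidegree by $C^{i+1}$. These statements pass to \'etale cohomology over $\overline\F_q$ by the comparison for tame Hurwitz schemes used in \cite{LWZB,LL}. For $q>4C^2$, the trace formula and Deligne's bounds give $O(q^d)$ points in each multidegree.

Now let all entries be large. The space for $\Gamma$ is then the colored configuration space. The lifting invariant \cite[\S12]{LWZB} identifies the geometric components above it with a torsor under the reduced Schur multiplier $H_2(G,\mathfrak c)$, on which Frobenius acts by an affine map with linear part $q^{\pm1}$. The group $H_2(G,\mathfrak c)$ is a $p$-group, because the prime-to-$p$ part of $H_2(G,\Z)$ is generated by commuting pairs in $\Gamma$. Since $p\nmid q-1$, exactly one component is fixed.

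This component is a finite \'etale cover of the space for $\Gamma$, so pullback on cohomology is injective. It is an isomorphism in degrees at most $i_0$ if all entries exceed $Ii_0+J$. The two point counts then differ by $O(2^{-i_0}q^d)$. Sum over the multidegrees, and let first $X$ and then $i_0$ tend to infinity.
\end{proof}

\section{Proofs of the main theorems}\label{s7}

Suppose that $n\ge1$, and exclude for the moment the case that $p=2$ and $e$ is exceptional. Let $1\le h_0(X)\le\cL^\epsilon$. The condition $h(K)\le h_0$ is constant on boxes. Among the fields that satisfy it, those outside regular boxes contribute $o(1)$ to the $M$-moment, by \eqref{trivial}, Lemma~\ref{boxes} and Cauchy--Schwarz. So do rare events in the regular boxes, by the upper bounds in Propositions~\ref{compare} and~\ref{first}. Propositions~\ref{generic}, \ref{first}(1) and~\ref{higher}, with induction on the exponent of $M$, now give
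\begin{equation}\label{trunc}
\E_X\Bigl[1_{h(K)\le h_0}\Bigl(\#\Sur(\Cl_e(K),M)-\frac{1+1_\Omega\,p(p^{\rk M}-1)}{|M|}\Bigr)\Bigr]\longrightarrow0.
\end{equation}
Recall that $\epsilon$ depends only on $\Gamma$, $p$ and $M$.

We use the following form of the moment theorem \cite{SW}. If the moments of a sequence of random finite $R/\pi^j$-modules converge to those of a probability measure, and the limiting moments are bounded, then the distributions converge to that measure. The measure $\mu$ has moments $1/|M|$ by \cite[Proposition 12.1]{Liu}. For large $j$, the event $\Cl_e(K)\simeq M$ can be tested modulo $\pi^j$.

\begin{proof}[Proof of Theorem~\ref{B}]
Here $h(K)=1$. If $e$ is not exceptional, \eqref{trunc} is \eqref{M}, and \eqref{P} follows from the moment theorem.

Let $e$ be exceptional and $p$ odd, and regard $\chi|_{\cG_p}$ as a character of $\Q_p^\times$. Since $\psi_p(p)=0$ and $\psi_p(1+p)\ne0$, the event $\Omega$ says that $\chi(1+p)$ has larger order than $\chi(p)$. By \cite[Theorem 2.1]{Wood1}, each homomorphism $\Q_p^\times\to\Gamma$ occurs with limiting probability proportional to $1$ if it is unramified and to $1/p$ otherwise. Hence
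\[
\PP_X(\Omega)\longrightarrow\frac a{a+p-1}\sum_{j=1}^n\frac{p^j-p^{j-1}}{p^n}\cdot\frac{p^{j-1}}{p^n}=\rho,
\]
and \eqref{trunc} gives the stated moments.

Consider the measure $\mu'(H)=p\,\#\Sur(H,\F_p)\,\mu(H)$. A pair of surjections from $H$ onto $\F_p$ and $M$ has as its image either $\F_p\times M$ or the graph of a surjection $M\to\F_p$. So $\mu'$ is a probability measure with moments $(1+p(p^{\rk M}-1))/|M|$. By the moment theorem, the limiting law is $(1-\rho)\mu+\rho\mu'$.

Finally, let $e$ be exceptional and $p=2$. Propositions~\ref{compare}, \ref{first}(3) and~\ref{generic} give, for every $k$ and all large $X$,
\[
2^{k^2/2-O_\Gamma(k)}\le\E_X\,2^{k\rk\Cl_e(K)}\le O_k(1).
\]
Under $\mu$ this moment is at most the number of subspaces of $\F_2^k$, which is $2^{k^2/4+O(k)}$. So \eqref{M} fails for some $M$. The upper bounds give uniform integrability, so \eqref{P} cannot hold for all $M$ either.
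\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Choose $h_0=\cL^{o(1)}$ with $\PP_X(h(K)\le h_0)\to1$. By \eqref{trunc}, all moments conditioned on this event converge to $1/|M|$. The moment theorem gives \eqref{P}.

Let $Q=\Q$, $p=3$ and $m=2$. Then $h(K)=h_3(d)$ is the size of the $3$-torsion of the class group of the real quadratic field $L$, of discriminant $d$. Let $f(\ell)$ count the $\varphi_\ell$ for which $\theta$ is ramified, and put $f'(\ell)=a_\ell-f(\ell)$. These functions have positive mean values $\alpha$ and $\beta$ on the primes. The sieve bound \cite[Theorem 2.3]{CKPS}, applied to quadratic discriminants weighted by $h_3-1$ as in \cite[\S3]{CKPS}, gives
\[
\sum_{0<d\le Y}h_3(d)\prod_{\ell\mid d}f(\ell)\ll Y(\log Y)^{\alpha-1}.
\]
Summing also over the remaining ramified primes with weight $f'$, we obtain
\[
\sum_{K\in\cA(X)}h(K)\ll X\cL^{\alpha+\beta-1}\ll\#\cA(X).
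\]
The hypothesis follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{B} we may assume that $m>1$. Part (2) follows from Theorem~\ref{C} and Proposition~\ref{hurwitz} with $k=1$.

For (1), suppose first that $n\ge1$. By \eqref{trivial} and Proposition~\ref{compare}, we have $\#\Sur(\Cl_e(K),M)\ll C^\omega h(K)^{k}$ for some $k$ depending on $M$. By Cauchy--Schwarz, the fields with $h(K)>\cL^\epsilon$ contribute
\[
\ll\cL^{C-\epsilon j}\bigl(\E_Xh(K)^{2k+2j}\bigr)^{1/2}
\]
for every $j$. Take $j>C/\epsilon$, which is independent of $q$. For large $q$, Proposition~\ref{hurwitz} makes this contribution $o(1)$, and \eqref{trunc} gives \eqref{M}.

If $n=0$, then $H_\chi=H_\theta$. Propositions~\ref{compare}, \ref{generic} and~\ref{hurwitz} show that $\Cl_e(K)\simeq H_\theta$ with probability tending to $1$. Both modules have $O(h(K)^k)$ surjections onto $M$, and this bound has bounded second moment for large $q$. So the two moments have the same limit, which is $1/|M|$.
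\end{proof}

\end{document}
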